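\documentclass[11pt,a4paper,reqno]{article}
\usepackage[a4paper,width=145mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathrm P}
\newcommand{\Q}{\mathrm Q}
\newcommand{\E}{\mathrm E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\pun}{p_{\mathrm{unif}}}

\begin{document}
\title{Continuity and locality of percolation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Bernoulli bond percolation on graphs of bounded degree that satisfy a $d$-dimensional isoperimetric inequality and are otherwise arbitrary. On transitive graphs with $p_c<1$, the phase transition is now known to be continuous and its location to be local. We extend both facts to graphs with no symmetry, with uniform percolation in the role of percolation. For $d>2$, uniform percolation is equivalent to a finite-size criterion at the same parameter. It therefore fails at its threshold, and it forces finite clusters to have stretched-exponential tails. For $d>1$, the criterion remains valid after a small sprinkling, which extends Schramm's locality principle to non-transitive graphs. On unimodular transitive graphs, we obtain explicit rates for the decay of the critical cluster and for the locality of $p_c$. The main tool is an entropy inequality: conditioning two clusters to be distinct cannot make a gap between them likely.
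\end{abstract}

\section{Introduction}

\subsection{General context}

A guiding aim of the programme of Benjamini and Schramm \cite{BS96} is to identify the geometric features of a graph that govern percolation on it. For the subcritical phase, very little geometry is needed. The supercritical phase was long understood only on $\mathbb Z^d$, through the theorem of Grimmett and Marstrand \cite{GM90}, whose proof steers clusters by means of the reflections of the lattice. Contreras, Martineau and Tassion \cite{CMT24} removed the reflections and treated all transitive graphs of polynomial growth. They also pointed out that a robust approach to the supercritical phase was missing. This paper gives an approach that uses no automorphism at all and that is precise enough to reach the critical point.

\paragraph{Geometric framework: isoperimetric dimension}
Fix an integer $\Delta\ge2$ and real numbers $d>1$ and $\kappa>0$. Let $\cG=\cG(\Delta,d,\kappa)$ be the class of infinite connected graphs $G=(V,E)$ with degrees at most $\Delta$ such that
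\begin{equation}\label{eq:iso}
|\partial S|\ge\kappa|S|^{\frac{d-1}{d}}\qquad\text{for every finite }S\subset V,
\end{equation}
where $\partial S$ is the edge boundary of $S$. Up to the value of $\kappa$, this condition is invariant under quasi-isometries of bounded degree graphs. Every quasi-transitive graph of superlinear growth satisfies it with $d=2$, and every one of superquadratic growth satisfies it with $d=3$ (see \cite[Chapters 6 and 7]{LP16}). Non-amenable graphs satisfy it for all $d$. Hartarsky, Severo and Teixeira \cite{HST26} recently proved that \eqref{eq:iso} implies $p_c<1$, which answers a question from \cite{BS96}.

\paragraph{The transitive theory}
Three general theorems now describe the transition on transitive graphs with $p_c<1$.
\begin{itemize}
\item \emph{Locality.} The critical parameter is continuous for local convergence. This conjecture of Schramm \cite{BNP11} was proved by Easo and Hutchcroft \cite{EH23}, after the cases treated in \cite{Hut20,CMT23}.
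\item \emph{Supercritical sharpness.} Above $p_c$, large finite clusters are as unlikely as isoperimetry suggests. This is the main result of \cite{CMT24} for polynomial growth, and is due to Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST26} in general.
\item \emph{Continuity.} There is no infinite cluster at $p_c$. For $\mathbb Z^d$, this was obtained in \cite{Ant26} by proving an inequality conjectured by Kozma and Nitzan \cite{KN24}; see the expositions \cite{BR26,Gou26}. A proof for all quasi-transitive graphs is given in the preprint \cite{OAI26}.
\end{itemize}

\paragraph{Uniform percolation}
Without transitivity, the existence of an infinite cluster may depend on a negligible part of the graph, so one has to ask for percolation everywhere. Following \cite{Sch99,HPS99}, we say that $G$ \emph{percolates uniformly} at $p$ if
\[
\lim_{r\to\infty}\ \inf_{x\in V}\ \P_p[B_r(x)\lr\infty]=1 .
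\]
Let $\pun(G)$ be the infimum of such $p$. Clearly $p_c\le\pun$. On a quasi-transitive graph, uniform percolation is equivalent to the existence of an infinite cluster, and $\pun=p_c$.

\subsection{Main results}

The first theorem states that the transition is continuous on every graph of isoperimetric dimension larger than two.

\begin{theorem}\label{thm:cont}
Let $G\in\cG(\Delta,d,\kappa)$ with $d>2$. Then $G$ does not percolate uniformly at $\pun(G)$. Moreover, for every $p>\pun(G)$ there exist $c,C>0$ such that
\[
\forall x\in V\ \ \forall n\ge1\qquad \P_p[n\le|C_x|<\infty]\le C\exp\big(-cn^{\frac{d-2}{16d}}\big).
\]
\end{theorem}

The second theorem concerns locality. A sequence $(G_j)$ is \emph{locally modelled on $G$} if, for every $R$ and all $j$ large enough, each ball of radius $R$ in $G_j$ is isomorphic, as a rooted graph, to some ball of radius $R$ in $G$.

\begin{theorem}\label{thm:loc}
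Let $d>1$, and let $G,G_1,G_2,\ldots\in\cG(\Delta,d,\kappa)$ with $(G_j)$ locally modelled on $G$. Then
\[
\limsup_{j\to\infty}\pun(G_j)\le\pun(G)<1 .
\]
If $G$ is transitive, then $p_c(G_j)\to p_c(G)$, whether or not the graphs $G_j$ have any symmetry.
\end{theorem}

The method is quantitative, and so it also gives new information in the transitive case. Recall that Cayley graphs and amenable transitive graphs are unimodular.

\begin{theorem}\label{thm:rate}
Let $d>1$. There exist $c,C>0$, depending only on $(\Delta,d,\kappa)$, such that the following holds for all unimodular transitive graphs $G,G'\in\cG(\Delta,d,\kappa)$.
\begin{enumerate}[label=(\roman*)]
\item If $d>2$, then $\P_{p_c(G)}[|C_o|\ge n]\le C(\log n)^{-c}$ for every vertex $o$ of $G$ and every $n\ge2$.
\item If $G$ and $G'$ have isomorphic balls of radius $R\ge2$, then $|p_c(G)-p_c(G')|\le C(\log R)^{-c}$.
\end{enumerate}
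\end{theorem}

\subsection{Comments}

\paragraph{The main inequality}
On any finite graph, for any two distinct vertices $x,z$ and any set of vertices $Y$, we prove that
\begin{equation}\label{eq:intro}
\P\big[Y\nlr\{x,z\}\ \big|\ x\nlr z\big]\le\P\big[Y\nlr\{x,z\}\big]^{1/8}.
\end{equation}
The bound does not depend on how unlikely the conditioning is, and it survives further increasing conditions on the two clusters. A classical difficulty in the supercritical regime is that two large clusters might be kept apart by a thick layer belonging to neither. Inequality \eqref{eq:intro} rules this out.

\paragraph{Comparison with the transitive results}
For quasi-transitive graphs of superquadratic growth, including $\mathbb Z^3$, Theorem~\ref{thm:cont} gives a proof of $\theta(p_c)=0$ that uses neither the Kozma--Nitzan inequality nor any steering. We know of no earlier rate in the generality of Theorem~\ref{thm:rate}. Under exponential growth, which covers the non-unimodular case, a power law for the critical cluster is known \cite{Hut20}. Theorem~\ref{thm:loc} contains the theorem of \cite{BNP11} on uniformly non-amenable regular graphs of large girth. Unlike \cite{EH23}, it assumes an isoperimetric inequality common to the whole sequence.

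\paragraph{The role of uniformity}
Theorem~\ref{thm:cont} is false if uniform percolation is replaced by the existence of an infinite cluster. A spherically symmetric tree in which vertices have two or three children, and whose $n$th level has size of order $n^22^n$, is non-amenable and percolates at $p_c=1/2$ (see \cite[Chapter 5]{LP16}). For \emph{repetitive} graphs, such as those of three-dimensional quasicrystals, uniform percolation simply means $\inf_x\P_p[x\lr\infty]>0$: see Lemma~\ref{lem:rep}.

\paragraph{What is not proved}
We do not know whether Theorem~\ref{thm:cont} holds for $1<d\le2$. In particular, we do not recover continuity on transitive graphs of quadratic growth. The stretching exponent in Theorem~\ref{thm:cont} is smaller than the exponent $(d-1)/d$ of \cite{CMT24,DERST26}, and the logarithms in Theorem~\ref{thm:rate} should be replaceable by powers.

\paragraph{Related works}
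The closest relative of \eqref{eq:intro} that we know is a theorem of Gladkov \cite{Gla24}. It states that if three vertices are likely to be all connected and also likely to be all separated, then each of them is likely to be connected to exactly one of the others. Measures conditioned on a disconnection were studied in \cite{BHK06}, and the relative entropy of explorations was used in \cite{DM23}. Counting contacts between clusters along paths is inspired by the bound of Lebowitz and Pfister on the Ising surface tension \cite{LP81}, and contacts are also central in \cite{DERST26}. Our upper bound on their number is the fluctuation argument of Aizenman, Kesten and Newman \cite{AKN87}, in a form close to \cite{Hut20}. The random partition of Section~\ref{sec:geom} is taken from \cite{CKR05}.

\subsection{Definitions and notation}

The parameters $\Delta$, $d$ and $\kappa$ are fixed throughout, and we set
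\begin{equation}\label{eq:const}
\gamma=\begin{cases}\frac{d-2}{16d}&\text{if }d>2,\\[2pt] \frac{d-1}{8d}&\text{if }1<d\le2,\end{cases}
\qquad\qquad \delta=\tfrac13\big(1-2^{-\gamma}\big)^8 .
\end{equation}
Note that $\gamma\le1/16$ and $\delta<1/4$.

\paragraph{Percolation}
Under $\P_p$, edges are open independently with probability $p$. The cluster $C_x$ of $x$ is regarded as a subgraph, and $|C_x|$ is its number of vertices. We write $A\lr B$ if an open path, possibly of length zero, joins $A$ to $B$. The ball of radius $r$ around $x$ is $B_r(x)$. The standard monotone coupling of all parameters is denoted by $\mathbf P$, and $C^p_x$ is the cluster of $x$ at parameter $p$. For $s\ge0$, let
\[
p\oplus s=1-(1-p)e^{-s}\le p+s .
\]

\paragraph{Exploration}
To \emph{explore from a set $Y$}, fix an ordering of the edges, and repeatedly reveal the first unrevealed edge having an endpoint already known to be connected to $Y$. Stop when there is no such edge. The list of revealed edges and their states is the \emph{transcript}.

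\paragraph{Probes}
Let $m\ge1$ be an integer. A \emph{family of probes of size $m$} assigns to each $v\in V$ a probability measure $\mu_v$ on the connected sets of at most $m$ vertices containing $v$, in such a way that
\begin{equation}\label{eq:overlap}
\forall u\in V\qquad\sum_{v\in V}\mu_v(\{Y:u\in Y\})\le m .
\end{equation}
The sets charged by some $\mu_v$ are the \emph{probes} of the family. For instance, the singletons form a family of size $1$, and the balls $B_r(v)$ form a family of size $\Delta^{r+1}$. A family has \emph{strength $a$ at $(p,n)$} if each of its probes meets a cluster of at least $n$ vertices with $\P_p$-probability at least $a$.

\subsection{Organisation of the paper}

The three theorems follow from one finite-size criterion. It requires probes that are very likely to meet a large cluster, together with weaker probes of intermediate sizes. For Theorems~\ref{thm:cont} and~\ref{thm:loc}, the case $K=1$ is enough.

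\begin{proposition}\label{prop:main}
There exist $n_0$ and $C_0$, depending only on $(\Delta,d,\kappa)$, with the following property. Let $G\in\cG$, $p\in(0,1)$, $n\ge n_0$ and $K\ge1$. For $0\le k\le K$, let $\mu^k$ be a family of probes of size $m_k$ and of strength $a_k\in(0,1]$ at $(p,n)$, where $\mu^0$ is the family of singletons and $m_0=1$. Assume that
\begin{equation}\label{eq:crit}
a_K\ge1-\delta\qquad\text{and}\qquad W:=\prod_{k=0}^{K-1}2\Delta\, m_{k+1}^3\Big(\frac{32}{a_k}\Big)^{2+\log_2m_{k+1}}\le n^\gamma .
\end{equation}
\begin{enumerate}[label=(\alph*)]
\item If $d>2$, then $G$ percolates uniformly at $p$, and $\P_p[j\le|C_x|<\infty]\le C_0\exp(-j^\gamma/4)$ for all $x\in V$ and $j\ge n$.
\item If $1<d\le2$, then $G$ percolates uniformly at $p\oplus C_0n^{-\gamma}$.
\end{enumerate}
\end{proposition}

To prove it, we show that a cluster of $n$ vertices almost always has $2n$ vertices. This is done by bounding, from below and from above, the number of \emph{contacts} between a cluster of size about $n$ and the other large clusters.

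\paragraph{\it Section~\ref{sec:geom}: A geometric lemma}
We turn \eqref{eq:iso} into a statement about metrics on $G$. This is the only use of isoperimetry.

\paragraph{\it Section~\ref{sec:wall}: Absence of gaps via entropy}
We prove \eqref{eq:intro}. This section contains the main new idea and can be read on its own.

\paragraph{\it Section~\ref{sec:lower}: Lower bound on contacts via chaining}
We deduce that there are almost $n^{1-1/d}$ contacts on average.

\paragraph{\it Section~\ref{sec:upper}: Doubling the size of a cluster}
There cannot be many more than $n^{1/2}$ contacts, which settles the case $d>2$. For $d\le2$, we open one of the contacts by sprinkling.

\paragraph{\it Sections~\ref{sec:prop} and~\ref{sec:thms}: Conclusion}
We iterate the doubling to prove Proposition~\ref{prop:main}, and then choose probes for each theorem.

\section{A geometric lemma}\label{sec:geom}

Let $G\in\cG$ and let $\ell:E\to[0,\infty)$ have finite support. Let $d_\ell(u,v)$ be the minimal total $\ell$-length of a path from $u$ to $v$, and let $B^\ell(u,t)=\{v:d_\ell(u,v)\le t\}$. Given an integer $N\ge1$, define
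\[
\rho(u)=\sup\{t\ge0:|B^\ell(u,t)|\le N\},\qquad\text{with }\sup\emptyset=0 .
\]
The function $\rho$ is finite, vanishes outside a finite set, and satisfies $|\rho(u)-\rho(v)|\le d_\ell(u,v)$.

\begin{lemma}\label{lem:geom}
We have
\[
\sum_{u\in V}\rho(u)\le\frac{64}{\kappa}\,N^{1/d}\,(1+\log 2N)\sum_{e\in E}\ell(e).
\]
\end{lemma}

\begin{proof}
For $s\in\{2^i:i\in\mathbb Z\}$, let $U_s=\{u:s<\rho(u)\le2s\}$. Choose $t$ uniformly in $[0,s/4]$ and, independently, a uniform ordering of $U_s$. The \emph{cell} of $u\in U_s$ is the part of $B^\ell(u,t)$ that is not covered by the balls $B^\ell(u',t)$ with $u'$ earlier than $u$. The cells are disjoint, they cover $U_s$, and each has at most $N$ vertices. Call an edge \emph{cut} if it lies in the boundary of a cell. Applying \eqref{eq:iso} to every cell gives
\begin{equation}\label{eq:cut}
\kappa N^{-1/d}|U_s|\le2\,|\{e:e\text{ is cut}\}| .
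\end{equation}

Fix an edge $e$, and write $d_\ell(u,e)$ for the distance from $u$ to the nearer endpoint of $e$. Let $u_1,\dots,u_q$ be the elements of $U_s$ with $d_\ell(u,e)\le s/4$, listed by non-decreasing distance to $e$. Those within $s/4$ of a given endpoint are within $s/2$ of each other, so $q\le2N$.

Suppose that $e$ is cut, and let $u_i$ be the earliest vertex whose ball of radius $t$ contains an endpoint of $e$. This ball cannot contain both endpoints, so $d_\ell(u_i,e)\le t<d_\ell(u_i,e)+\ell(e)$. Moreover, $u_i$ is earlier than $u_1,\dots,u_{i-1}$. Hence $e$ is cut with probability at most
\[
\sum_{i=1}^q\frac{4\ell(e)}{s}\cdot\frac1i\le\frac{4\ell(e)}{s}(1+\log2N).
\]
This probability is zero unless an endpoint of $e$ has $\rho\in(3s/4,9s/4]$, which happens for at most four values of $s$. To conclude, take expectations in \eqref{eq:cut} and use $\sum_u\rho(u)\le\sum_s2s|U_s|$.
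\end{proof}

\section{Absence of gaps via entropy}\label{sec:wall}

In this section, the graph is any finite multigraph. Under $\P$, each edge $e$ is open with probability $p_e\in(0,1)$, independently of the others. A family of subgraphs is \emph{increasing} if it is stable under adding vertices and edges.

\begin{proposition}\label{prop:wall}
Let $x,z$ be vertices, let $\cA,\cB$ be increasing families of subgraphs, and suppose that the event $\cE=\{x\nlr z,\ C_x\in\cA,\ C_z\in\cB\}$ has positive probability. Then, for every set of vertices $Y$,
\[
\P\big[Y\nlr\{x,z\}\ \big|\ \cE\big]\le\P\big[Y\nlr\{x,z\}\big]^{1/8}.
\]
\end{proposition}

Here is the idea. Condition on $\cE$ and on $Y\nlr\{x,z\}$, and explore from $Y$. An edge is then biased towards being closed for two reasons only: it may lead to $C_x$, or it may lead to $C_z$. Once $C_z$ is known, keeping $x$ away from $z$ costs nothing, and only the first bias remains. The entropy of this bias is therefore controlled by the \emph{conditional} probability that we want to bound. The same holds for the second bias, and the next lemma allows us to add the two.

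For $p\in(0,1)$ and $a\in[0,1]$, let $k_p(a)$ be the relative entropy of the Bernoulli law of parameter $p(1-a)$ with respect to the Bernoulli law of parameter $p$.

\begin{lemma}\label{lem:kl}
The function $k_p$ is convex, and $k_p(a+b)\le4k_p(a)+4k_p(b)$ whenever $a,b\ge0$ and $a+b\le1$.
\end{lemma}

\begin{proof}
We have $k_p(0)=k_p'(0)=0$ and $k_p''(a)=w(a)/(1-a)$, where $w(a)=p/(1-p+pa)$ is positive and decreasing. By Taylor's formula,
\[
k_p(a)=a^2\int_0^1\frac{1-t}{1-at}\,w(at)\,dt .
\]
Let $I(a)=\int_0^1w(at)\,dt$. The fraction lies between $1-t$ and $1$, and both $1-t$ and $w(at)$ are non-increasing in $t$. Chebyshev's integral inequality thus gives $\frac12a^2I(a)\le k_p(a)\le a^2I(a)$. Since $I$ is decreasing, $k_p(a+b)\le8k_p(\frac{a+b}2)$, and convexity concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
Let $\cN=\{Y\nlr\{x,z\}\}$. We may assume that $\P[\cE\cap\cN]>0$. Set
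\[
\Q=\P[\,\cdot\mid\cE\cap\cN]\qquad\text{and}\qquad L=-\log\P[\cN\mid\cE].
\]
We must show that $-\log\P[\cN]\le8L$.

Let $\tau$ be the transcript of the exploration from $Y$. The letter $\sigma$ will denote an unfinished transcript, and also the event that $\tau$ begins with $\sigma$. Such a $\sigma$ determines the next edge $e=\{u,v\}$ to be revealed, where $u$ is known to be connected to $Y$. We write $k_\sigma$ for $k_{p_e}$. All sums below run over the $\sigma$ with $\Q[\sigma]>0$.

\medskip\noindent\textbf{Step 1: the bias of an edge.}
Fix $\sigma$, take a configuration in $\cE\cap\cN\cap\sigma$, and consider changing the state of $e$. The vertex $u$ belongs to neither $C_x$ nor $C_z$. If the same is true of $v$, the change affects neither these two clusters nor the events $\cE$, $\cN$ and $\sigma$. If $v\in C_x\cup C_z$, then $e$ is closed and opening it destroys $\cN$. Consequently, under $\Q[\,\cdot\mid\sigma]$, the clusters $C_x$ and $C_z$ are determined by the edges other than $e$, and
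\begin{equation}\label{eq:bias}
\Q[e\text{ is open}\mid\sigma,C_x,C_z]=p_e\big(1-\mathbf 1_{v\in C_x}-\mathbf 1_{v\in C_z}\big).
\end{equation}
Define $\alpha_\sigma=\Q[v\in C_x\mid\sigma]$ and $\beta_\sigma=\Q[v\in C_z\mid\sigma]$.

\medskip\noindent\textbf{Step 2: the total entropy is large.}
The event $\cN$ is determined by $\tau$, and $\Q[\cN]=1$. The relative entropy of the law of $\tau$ under $\Q$ with respect to its law under $\P$ is therefore at least $-\log\P[\cN]$. Computing it with the chain rule and \eqref{eq:bias}, we get
\begin{equation}\label{eq:total}
-\log\P[\cN]\le\sum_\sigma\Q[\sig\mathstrut]\,k_\sigma(\alpha_\sigma+\beta_\sigma).
\end{equation}

\medskip\noindent\textbf{Step 3: the entropy of one side is small.}
Let $D$ be a subgraph with $\Q[C_z=D]>0$, so that $D$ contains neither $x$ nor a vertex of $Y$. Let $\P^D$ be the measure obtained from $\P$ by closing all edges with an endpoint in $D$. On the remaining edges, $\Q[\,\cdot\mid C_z=D]$ coincides with $\P^D[\,\cdot\mid C_x\in\cA,\ Y\nlr x]$. Set
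\[
q(D)=\P[\cN\mid\cE,\ C_z=D]=\P^D[Y\nlr x\mid C_x\in\cA].
\]
Let $\tau_0$ be a finished transcript that does not reach $x$. Conditionally on $\tau=\tau_0$, the cluster $C_x$ is a percolation cluster in a smaller graph. As $\cA$ is increasing,
\[
\Q[\tau=\tau_0\mid C_z=D]=\frac{\P^D[\tau=\tau_0,\ C_x\in\cA]}{\P^D[C_x\in\cA,\ Y\nlr x]}\le\frac{\P^D[\tau=\tau_0]}{q(D)} .
\]
Hence the law of $\tau$ under $\Q[\,\cdot\mid C_z=D]$ has relative entropy at most $-\log q(D)$ with respect to its law under $\P^D$.

We again use the chain rule. Write $\alpha_\sigma(D)=\Q[v\in C_x\mid\sigma,\ C_z=D]$. If $v\in D$, then $e$ is closed under both measures and $\alpha_\sigma(D)=0$. Otherwise, by \eqref{eq:bias}, the conditional probabilities that $e$ is open are $p_e(1-\alpha_\sigma(D))$ and $p_e$. In both cases, the step contributes $k_\sigma(\alpha_\sigma(D))$, so that
\[
\sum_\sigma\Q[\sigma\mid C_z=D]\,k_\sigma(\alpha_\sigma(D))\le-\log q(D).
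\]
Average this over $D$, whose law under $\Q$ is $\Q[C_z=D]=e^Lq(D)\,\P[C_z=D\mid\cE]$. Jensen's inequality, applied on each side, gives
\begin{equation}\label{eq:oneside}
\sum_\sigma\Q[\sigma]\,k_\sigma(\alpha_\sigma)\le\log\sum_D\frac{\Q[C_z=D]}{q(D)}\le L .
\end{equation}

Exchanging the roles of $x$ and $z$ gives the same bound for $\beta_\sigma$. By Lemma~\ref{lem:kl}, the right-hand side of \eqref{eq:total} is at most $8L$.
\end{proof}

\section{Lower bound on contacts via chaining}\label{sec:lower}

In this section and the next, we fix $G\in\cG$, families $\mu^0,\dots,\mu^K$, and numbers $m_k$, $a_k$ and $W$ as in Proposition~\ref{prop:main}. The definition of $W$ gives $m_k\le W$ for all $k$, and $a_k\ge1/W$ for $k<K$. To leave room for an induction, we call a pair $(p,n)$ with $p\in(0,1)$ \emph{good} if
\begin{itemize}
\item $W\le n^\gamma$,
\item $\mu^k$ has strength $a_k/2$ at $(p,n)$ for every $k<K$,
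\item $\mu^K$ has strength $1-2\delta$ at $(p,n)$.
\end{itemize}
``For $n$ large'' will always mean larger than a constant depending only on $(\Delta,d,\kappa)$.

\subsection{An auxiliary finite graph}

Fix a good pair $(p,n)$, a vertex $x$ and $s\ge0$. Set
\[
h=\frac{\log(1/\delta)}{n},\qquad M=\lceil n^{1+\gamma}\rceil,\qquad t_n=n^{1-\frac1d-6\gamma}.
\]
Let $\Lambda=B_{2n}(x)$, and identify all the vertices outside $\Lambda$ to a single vertex $g$. Replace each edge having an endpoint in $\Lambda$ by a \emph{red} edge, open with probability $p$, and a \emph{blue} edge, open with probability $1-e^{-s}$. When $s=0$, the blue edges are omitted. Finally, join each vertex of $\Lambda$ to $g$ by a \emph{ghost} edge, open with probability $1-e^{-h}$. Write $\P$ and $\E$ for the resulting product measure and expectation. Vertices of $V\setminus\Lambda$ are considered to belong to $C_g$.

Define the event
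\[
\cE=\{x\nlr g,\text{ and the red cluster of $x$ has at least $n$ vertices}\}.
\]
On $\{x\nlr g\}$, let $T$ be the number of \emph{contacts}, that is, of edges of $G$ with one endpoint in $C_x$ and the other in $C_g$. Note that $T\le\Delta|C_x|$.

\begin{proposition}\label{prop:lower}
For $n$ large,
\[
\E[T\,\mathbf 1_\cE]\ge t_n\big(\P[\cE]-ne^{-n^\gamma}\big).
\]
\end{proposition}

We record two effects of the ghost edges. First, a given set of $j$ vertices of $\Lambda$ has no open ghost edge with probability $e^{-hj}$, and $je^{-hj}$ is decreasing for $j\ge M$. Conditioning on the red and blue edges, we get
\begin{equation}\label{eq:big}
\E\big[|C_x|\,\mathbf 1_{x\nlr g,\ |C_x|>M}\big]\le Me^{-hM}\le Me^{-n^\gamma}.
\end{equation}
Second, a $p$-cluster of $G$ with at least $n$ vertices either leaves $\Lambda$, or has an open ghost edge with probability at least $1-\delta$. Hence $\P[Y\nlr g]\le1-a_k/4$ for the probes of $\mu^k$ with $k<K$, and $\P[Y\nlr g]\le3\delta$ for those of $\mu^K$. By \eqref{eq:const}, every probe $Y$ of $\mu^k$ thus satisfies
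\begin{equation}\label{eq:lambda}
1-\P[Y\nlr g]^{1/8}\ge\lambda_k,\qquad\text{where }\lambda_k=\begin{cases}a_k/32&\text{if }k<K,\\ 2^{-\gamma}&\text{if }k=K.\end{cases}
\end{equation}

\subsection{An approximate triangle inequality}

For $u,v\in V$, let $Y\sim\mu^k_u$ and $Y'\sim\mu^k_v$ be independent of each other and of the configuration. Define
\[
D_k(u,v)=\P[\cE,\ Y\text{ meets }C_x,\ Y'\text{ meets }C_g]\qquad\text{and}\qquad S_k=\sum_{(u,v)}D_k(u,v),
\]
where the sum is over ordered pairs of neighbours in $G$. Only finitely many terms are non-zero, and $S_0=\E[T\,\mathbf 1_\cE]$.

\begin{lemma}\label{lem:chain}
For every $j\ge1$ and all vertices $v_0,\dots,v_j$,
\[
D_k(v_0,v_j)\le\lambda_k^{-\lceil\log_2j\rceil}\sum_{i=1}^jD_k(v_{i-1},v_i).
\]
\end{lemma}

\begin{proof}
Let $u,v,w\in V$, take $Y,Y'$ as above, and take a third independent probe $Y''\sim\mu^k_w$. Given the three probes, the event defining $D_k(u,v)$ has the form required in Proposition~\ref{prop:wall}, with $z=g$. Conditionally on this event, by \eqref{eq:lambda}, the set $Y''$ meets $C_x\cup C_g$ with probability at least $\lambda_k$. Distinguishing which of the two clusters it meets, we obtain
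\[
\lambda_kD_k(u,v)\le D_k(w,v)+D_k(u,w).
\]
The lemma follows by induction on $j$, splitting the sequence at its middle.
\end{proof}

The next lemma passes from large probes to actual contacts.

\begin{lemma}\label{lem:descent}
We have $S_K\le W\,\E[T\,\mathbf 1_\cE]$.
\end{lemma}

\begin{proof}
Let $k<K$ and $m=m_{k+1}$. Let $u,v$ be neighbours, and condition on $Y\sim\mu^{k+1}_u$ and $Y'\sim\mu^{k+1}_v$. The set $Z=Y\cup Y'$ is connected and has at most $2m$ vertices. If $\cE$ occurs, $Y$ meets $C_x$ and $Y'$ meets $C_g$, then there are distinct $y\in Y$ and $y'\in Y'$ with $y\in C_x$ and $y'\in C_g$.

There are at most $m^2$ such pairs. For each of them, we use that a probe contains its base vertex, and apply Lemma~\ref{lem:chain} to a self-avoiding path in $Z$:
\[
\P[\cE,\ y\in C_x,\ y'\in C_g]\le D_k(y,y')\le\lambda_k^{-2-\log_2m}\sum_{(a,b):\,a\in Z}D_k(a,b).
\]
The sum is over ordered pairs of neighbours. Now average over $Y,Y'$ and sum over $(u,v)$. For a fixed vertex $a$, the probabilities that $a\in Z$ add up to at most $2\Delta m$, by \eqref{eq:overlap}. Therefore $S_{k+1}\le2\Delta m^3\lambda_k^{-2-\log_2m}S_k$, and it remains to multiply these inequalities.
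\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

Write $D=D_K$ and $m=m_K$. We apply Lemma~\ref{lem:geom} with
\[
\ell(\{u,v\})=D(u,v)+D(v,u)\qquad\text{and}\qquad N=4mM,
\]
so that $\sum_e\ell(e)=S_K$. With $Y\sim\mu^K_u$ and $Y'\sim\mu^K_v$ independent, define
\begin{align*}
f(u)&=\P[\cE,\ Y\text{ meets }C_x],\\
b(u)&=\P[\cE,\ Y\text{ meets }C_x,\ |C_x|>M],\\
J(u,v)&=\P[\cE,\ Y\text{ and }Y'\text{ both meet }C_x,\ |C_x|\le M].
\end{align*}
We claim that
\begin{equation}\label{eq:rho}
\forall u\in V\qquad\rho(u)\ge(2N)^{-\gamma}\big(\tfrac12f(u)-b(u)\big).
\end{equation}

To see this, assume that $f(u)>0$ and let $t>\rho(u)$, so that $|B^\ell(u,t)|>N$. At least $N$ vertices $v\ne u$ are then joined to $u$ by a path with at most $N$ edges and $\ell$-length at most $t$. Indeed, either this is true of all the vertices of the ball, or some self-avoiding path from $u$ of $\ell$-length at most $t$ has more than $N$ edges, and we take the first $N$ vertices after $u$ on it.

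By \eqref{eq:overlap}, we have $\sum_vJ(u,v)\le mMf(u)$, so fewer than $N$ vertices $v$ satisfy $J(u,v)>f(u)/4$. Among the $N$ vertices just found, we can thus choose $v$ with $J(u,v)\le f(u)/4$. Proposition~\ref{prop:wall} and \eqref{eq:lambda}, applied to the event defining $f(u)$ and to the set $Y'$, give
\[
\tfrac34f(u)\le\lambda_Kf(u)\le D(u,v)+J(u,v)+b(u).
\]
On the other hand, Lemma~\ref{lem:chain} gives $D(u,v)\le2^{\gamma\lceil\log_2N\rceil}t\le(2N)^\gamma t$. Letting $t$ decrease to $\rho(u)$ proves \eqref{eq:rho}.

We now sum \eqref{eq:rho} over $u$. Since a probe contains its base vertex, $\sum_uf(u)\ge n\P[\cE]$. By \eqref{eq:overlap} and \eqref{eq:big}, $\sum_ub(u)\le mMe^{-n^\gamma}$. Lemmas~\ref{lem:geom} and~\ref{lem:descent} therefore yield
\[
\E[T\,\mathbf 1_\cE]\ge\frac{\kappa\,n\,N^{-1/d}(2N)^{-\gamma}}{128\,W(1+\log2N)}\Big(\P[\cE]-\frac{2mM}{n}e^{-n^\gamma}\Big).
\]
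Recall that $m\le W\le n^\gamma$, so that $N\le8n^{1+2\gamma}$. Since $\gamma+(1+2\gamma)(\frac1d+\gamma)\le\frac1d+5\gamma$, the prefactor is at least $t_n$ for $n$ large. Also, $2mM/n\le n$ for $n$ large. This proves the proposition. \qed

\section{Doubling the size of a cluster}\label{sec:upper}

Set $s_n=0$ if $d>2$, and $s_n=n^{-\gamma}$ if $1<d\le2$.

\begin{proposition}\label{prop:double}
If $(p,n)$ is good and $n$ is large, then for every $x\in V$,
\[
\mathbf P\big[|C^p_x|\ge n,\ |C^{p\oplus s_n}_x|<2n\big]\le e^{-n^\gamma/2}.
\]
\end{proposition}

We keep the notation of Section~\ref{sec:lower}. For $d>2$, we need the following version of the argument of \cite{AKN87}.

\begin{lemma}\label{lem:akn}
Assume that $s=0$. For every $t>0$,
\[
\P[x\nlr g,\ |C_x|\le M,\ T\ge t]\le2\exp\Big(-\frac{p^2t^2}{8\Delta M}\Big).
\]
\end{lemma}

\begin{proof}
Let $X$ be the sum of $p-\mathbf 1_{e\text{ open}}$ over the red edges $e$ with an endpoint in $C_x$. Let $X'$ be the same sum restricted to the edges with no endpoint in $C_g$. If $x\nlr g$, the omitted edges are exactly the contacts, and they are closed, so $X-X'=pT$. On the event under consideration, we thus have $X\ge pt/2$ or $X'\le-pt/2$, and each sum has at most $\Delta M$ terms.

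When we explore from $x$, the states of the successively revealed red edges are independent Bernoulli variables of parameter $p$. So $X$ is a value taken by a centred random walk with steps bounded by $1$. By the maximal form of Azuma's inequality, this walk reaches $pt/2$ within $\Delta M$ steps with probability at most $\exp(-p^2t^2/(8\Delta M))$. Conditionally on $C_g$, the edges with no endpoint in $C_g$ retain their product law. Exploring from $x$ in those edges gives the same bound for $-X'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:double}]
We first show that, for $s=s_n$,
\begin{equation}\label{eq:small}
\P[\cE]\le3ne^{-n^\gamma}.
\end{equation}

\noindent\textbf{Case 1: $d>2$.} Here $t_n=n^{\frac12+2\gamma}$. We must have $p\ge1/(2\Delta)$. Otherwise, by path counting, every cluster would have expected size at most $2$, and a probe of $\mu^K$ would meet a cluster of $n$ vertices with probability at most $2n^{\gamma-1}<1-2\delta$.

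Split $\E[T\,\mathbf 1_\cE]$ according to whether $T<t_n/2$ and whether $|C_x|\le M$. Lemma~\ref{lem:akn} and \eqref{eq:big} give
\[
\E[T\,\mathbf 1_\cE]\le\frac{t_n}2\P[\cE]+2\Delta M\exp\Big(-\frac{p^2t_n^2}{32\Delta M}\Big)+\Delta Me^{-n^\gamma}.
\]
Since $t_n^2/M\ge n^{3\gamma}/2$, the last two terms add up to at most $2\Delta Me^{-n^\gamma}$ for $n$ large. Comparing with Proposition~\ref{prop:lower}, we get $\P[\cE]\le(2n+4\Delta M/t_n)e^{-n^\gamma}$, which implies \eqref{eq:small}.

\medskip\noindent\textbf{Case 2: $1<d\le2$.} Here $t_n=n^{2\gamma}$. Let $F(s)$ be the probability of $\cE$ as a function of $s$. The event $\cE$ is decreasing in the blue edges, and its closed pivotal blue edges are exactly the contacts. By Russo's formula and Proposition~\ref{prop:lower},
\[
F'(s)=-\E[T\,\mathbf 1_\cE]\le-t_n\big(F(s)-ne^{-n^\gamma}\big).
\]
Hence $F(s_n)\le e^{-t_ns_n}+ne^{-n^\gamma}$, which again implies \eqref{eq:small}.

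\medskip
To conclude, realise the configurations at parameters $p$ and $p\oplus s_n$ by the red edges, and by the red and blue edges together. If $|C^p_x|\ge n$ and $|C^{p\oplus s_n}_x|<2n$, then the latter cluster lies in $\Lambda$. With conditional probability at least $e^{-2nh}=\delta^2$, it has no open ghost edge, and then $\cE$ occurs. The probability in the statement is therefore at most $3\delta^{-2}ne^{-n^\gamma}$, which is less than $e^{-n^\gamma/2}$ for $n$ large.
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:prop}

For $i\ge0$, define
\[
N_i=2^in,\qquad p_0=p,\qquad p_{i+1}=p_i\oplus s_{N_i},\qquad\varepsilon_i=\sum_{j\ge i}e^{-N_j^\gamma/2}.
\]
Let $p_\infty=\lim_ip_i$. If $d>2$, then $p_\infty=p$. If $C_0$ is chosen large enough, then in all cases $p_\infty\le p\oplus C_0n^{-\gamma}$ and $\varepsilon_i\le C_0e^{-N_i^\gamma/2}$. Choose $n_0$ such that, for all $n\ge n_0$, Proposition~\ref{prop:double} applies and
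\begin{equation}\label{eq:err}
n^\gamma\varepsilon_0\le\min\big(\delta,\tfrac12n^{-\gamma}\big).
\end{equation}

We prove by induction that every pair $(p_i,N_i)$ is good. This is clear for $i=0$. Assume that it holds for all indices less than $i$, and let $Y$ be a probe of $\mu^k$. Apply Proposition~\ref{prop:double} to each vertex of $Y$ at each earlier index. It follows that $Y$ meets a $p_i$-cluster of at least $N_i$ vertices with probability at least $a_k-m_k\varepsilon_0$. Recall that $m_k\le n^\gamma$, and that $a_k\ge n^{-\gamma}$ for $k<K$. By \eqref{eq:err}, this probability is at least $a_k/2$ for $k<K$, and at least $1-2\delta$ for $k=K$. The induction is complete.

Proposition~\ref{prop:double} thus applies at every index, and a union bound gives
\begin{equation}\label{eq:tail}
\forall x\in V\ \ \forall i\ge0\qquad\mathbf P\big[|C^{p_i}_x|\ge N_i,\ |C^{p_\infty}_x|<\infty\big]\le\varepsilon_i .
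\end{equation}
For $d>2$, choosing $i$ with $N_i\le j<2N_i$ gives the tail bound in (a).

It remains to check uniform percolation at $p_\infty$. Fix integers $q$ and $i$. On a geodesic ray from a vertex $x$, take $q$ vertices spaced $3(m_K+N_i)$ apart, starting with $x$, and take one probe of $\mu^K$ at each of them. The events that these probes meet a $p_i$-cluster of at least $N_i$ vertices depend on disjoint sets of edges, and each has probability at least $1/2$. By \eqref{eq:tail},
\[
\sup_{x\in V}\P_{p_\infty}[B_r(x)\nlr\infty]\le2^{-q}+qm_K\varepsilon_i\qquad\text{for }r\ge3q(m_K+N_i).
\]
The right-hand side is as small as we wish if we first choose $q$, and then $i$, large enough. \qed

\section{Proof of the theorems: choosing the probes}\label{sec:thms}

\subsection{Continuity and locality}

The next lemma shows that the criterion of Proposition~\ref{prop:main} is necessary for uniform percolation, and that it is stable under small changes of the parameter and of the graph.

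\begin{lemma}\label{lem:balls}
Suppose that $G\in\cG$ percolates uniformly at $p\in(0,1]$. There exists $r$ such that, for every sufficiently large $n$, one can find $p'\in(0,p)$ with the following property. If $G'\in\cG$ and every ball of radius $r+n$ in $G'$ is isomorphic to such a ball in $G$, then $G'$ satisfies the assumptions of Proposition~\ref{prop:main} at $(p',n)$.
\end{lemma}

\begin{proof}
Choose $r$ such that $\P_p[B_r(x)\lr\infty]\ge1-\delta/2$ for all $x$. Opening all the edges inside $B_r(x)$, we find $a_0>0$ such that $\P_p[x\lr\infty]\ge2a_0$ for all $x$. Take $K=1$, let $\mu^1$ be the family of balls of radius $r$, and set $m_1=\Delta^{r+1}$ and $a_1=1-\delta$. Then $W$ does not depend on $n$, so \eqref{eq:crit} holds for all sufficiently large $n$.

Fix such an $n$. Whether $\{x\}$ or $B_r(x)$ meets a cluster of at least $n$ vertices is determined by the edges inside $B_{r+n}(x)$, and there are at most $\Delta^{r+n+2}$ of them. Replacing $p$ by $p'$ thus changes these probabilities by at most $\Delta^{r+n+2}|p-p'|$. For $p'$ close enough to $p$, the two families have strengths $a_0$ and $a_1$ at $(p',n)$, in $G$ and hence in $G'$.
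\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Suppose that $G$ percolates uniformly at $p$. By Lemma~\ref{lem:balls} with $G'=G$ and Proposition~\ref{prop:main}(a), it percolates uniformly at some $p'<p$. Hence $p\ne\pun(G)$. If $p<1$, the assumptions of the proposition also hold at $(p,n)$ by monotonicity, which gives the tail bound. For $p=1$, that bound is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Apply Lemma~\ref{lem:balls} with $p=1$ and $G'=G$. Proposition~\ref{prop:main} gives $\pun(G)\le p'\oplus C_0n^{-\gamma}<1$. Next, let $p>\pun(G)$. For each sufficiently large $n$, the lemma applies to $G'=G_j$ for all large $j$. Hence $\limsup_j\pun(G_j)\le p+C_0n^{-\gamma}$. Let $n\to\infty$ and then $p\downarrow\pun(G)$.

Assume now that $G$ is transitive. Then $\limsup_jp_c(G_j)\le\pun(G)=p_c(G)$. The matching lower bound is classical. For $p<p_c(G)$, by \cite{DT16}, there is a finite set $S$ containing a given vertex $o$ such that
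\[
\varphi:=p\sum_{\{u,v\}\in E:\ u\in S,\ v\notin S}\P_p[o\lr u\text{ within }S]<1 .
\]
Choose $R$ with $S\subset B_{R-1}(o)$. For $j$ large, every vertex of $G_j$ lies in a corresponding copy of $S$. By the BK inequality, the probability that a given vertex of $G_j$ is connected to distance $kR$ is at most $\varphi^k$. Hence $p_c(G_j)\ge p$.
\end{proof}

\subsection{Rates on transitive graphs}

Balls may be too large to serve as efficient probes. We use pieces of clusters instead.

\begin{lemma}\label{lem:shapes}
Let $G\in\cG$ be unimodular and transitive, let $p\in(0,1)$, and let $m,n\ge1$ be integers. There is a family of probes of size $m$ with strength
\[
\frac{\P_p[|C_o|\ge mn]}{\P_p[|C_o|\ge m]}
\]
at $(p,n)$.
\end{lemma}

\begin{proof}
Explore from $o$, and stop as soon as $m$ vertices have been found. They form a connected set $S$, and all the revealed open edges lie inside $S$. For $C_o$ to have at least $mn$ vertices, some vertex of $S$ must be connected to at least $n$ vertices by unrevealed edges. Therefore
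\[
\P_p[|C_o|\ge mn]\le\P_p[|C_o|\ge m]\cdot\max_S\P_p[S\text{ meets a cluster of at least $n$ vertices}],
\]
where the maximum is over connected sets of $m$ vertices containing $o$. Fix a maximiser $S$, and let $\mu_v$ be uniform on the images of $S$ under the automorphisms mapping $o$ to $v$. By the mass-transport principle, the sum in \eqref{eq:overlap} equals $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Let $p\in(0,1)$. Set $m_0=1$, $m_k=2^{2^k}$ for $k\ge1$, and $u_k=\P_p[|C_o|\ge m_k]$. Let $j\ge1$ be an integer to be chosen below, and let $\eta=\delta/(j+1)$. Call an index $I$ a \emph{record} if $u_Ie^{\eta I}\ge u_ke^{\eta k}$ for all $k\le I$. We claim that there is $I_0=I_0(\Delta,d,\kappa)$ such that
\begin{equation}\label{eq:record}
\text{if $I\ge I_0$ is a record, then Proposition~\ref{prop:main} applies at }(p,m_{I-1}).
\end{equation}

Indeed, let $n=m_{I-1}$ and $K=I-j-1$. For $k\le K$, we have $m_kn\le m_I$. Lemma~\ref{lem:shapes} thus provides a family of size $m_k$ and strength $a_k:=e^{-\eta(I-k)}\le u_I/u_k$ at $(p,n)$. We have $a_K=e^{-\delta}\ge1-\delta$ and $\log(32/a_k)\le5+K-k$, so that
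\[
\log W\le\sum_{k=0}^{K-1}\Big(\log2\Delta+3\cdot2^{k+1}+(2+2^{k+1})(5+K-k)\Big)\le C_12^K,
\]
where $C_1$ depends only on $\Delta$. Since $\log n=2^{K+j}\log2$, condition \eqref{eq:crit} holds once $j$ is chosen with $\gamma2^j\log2\ge C_1$. It remains to take $I_0$ so large that $K\ge1$ and $n\ge n_0$.

\medskip\noindent(i) Let $d>2$ and $p=p_c(G)=\pun(G)$. By Theorem~\ref{thm:cont} and \eqref{eq:record}, there is no record $I\ge I_0$. A maximiser of $u_ie^{\eta i}$ over $0\le i\le k$ is a record, so $u_k\le e^{\eta(I_0-k)}$ for all $k$. For $m_k\le n<m_{k+1}$, we have $2^{k+1}>\log_2n$, and the bound follows with $c=\eta/\log2$.

\medskip\noindent(ii) We may assume that $R$ is large. Let $k$ be the largest index with $m_k\le R$, and set $\varepsilon=e^{-\eta k/2}$ and $p=p_c(G')+\varepsilon$. We show that $p_c(G)\le p_c(G')+2\varepsilon$. This is trivial if $p\ge1$, so assume that $p<1$.

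By the mean-field bound \cite{DT16}, we have $\P_p[o\lr\infty]\ge\varepsilon$ in $G'$. As the balls of radius $R$ agree, $u_k\ge\varepsilon$ in $G$. Let $I$ maximise $u_ie^{\eta i}$ over $0\le i\le k$. Then $I$ is a record, and $e^{\eta I}\ge u_ke^{\eta k}\ge e^{\eta k/2}$, so that $I\ge k/2\ge I_0$. By \eqref{eq:record},
\[
p_c(G)\le p+C_0m_{I-1}^{-\gamma}\le p_c(G')+2\varepsilon
\]
for $R$ large. Finally, $\varepsilon\le C(\log R)^{-\eta/(2\log2)}$, and the roles of $G$ and $G'$ can be exchanged.
\end{proof}

\subsection{Repetitive graphs}

We end by justifying a comment from the introduction. A graph is \emph{repetitive} if for every $R$ there exists $R'$ such that, for all vertices $x$ and $y$, some $y'\in B_{R'}(x)$ has $B_R(y')$ isomorphic to $B_R(y)$ as a rooted graph.

\begin{lemma}\label{lem:rep}
A repetitive graph $G\in\cG$ percolates uniformly at $p$ if and only if $\inf_x\P_p[x\lr\infty]>0$. If $d>2$, this holds exactly when $p>\pun(G)$.
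\end{lemma}

\begin{proof}
The direct implication was seen in the proof of Lemma~\ref{lem:balls}. Conversely, suppose that $\psi(r)=\inf_x\P_p[B_r(x)\lr\infty]$ increases to a limit $\psi>0$. Given $\varepsilon>0$, choose $r$ with $\psi(r)\ge(1-\varepsilon)\psi$. Fix a vertex $y$ and an integer $n$, and take the radius $R'$ associated with $R=r+n$. Choose $x$ with $\P_p[B_{R+R'}(x)\lr\infty]\le(1+\varepsilon)\psi$, and then $y'$ as in the definition.

The event that $B_r(y')$ meets a cluster of at least $n$ vertices depends only on edges inside $B_{R+R'}(x)$, so it is independent of $\{B_{R+R'}(x)\lr\infty\}$. Both events occur if $B_r(y')\lr\infty$. The first one thus has probability at least $(1-\varepsilon)/(1+\varepsilon)$, and the same holds with $y$ in place of $y'$. Letting $n\to\infty$ and then $\varepsilon\to0$ shows that $\psi=1$. The last assertion follows from Theorem~\ref{thm:cont}.
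\end{proof}

\end{document}
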